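\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\gp}[1]{\mathbf{#1}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Whi}{\mathcal{W}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Per}{\mathcal{A}}
\newcommand{\Mom}{\mathcal{M}}
\newcommand{\Deg}{\mathcal{D}}
\newcommand{\Lad}{\mathcal{L}}
\newcommand{\Sp}{\mathfrak{X}}
\newcommand{\wt}{\widetilde}
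\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}

\title[Motohashi's Formula for Isobaric Representations]{On Motohashi's Formula for Isobaric Representations of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be any isobaric sum of unitary cuspidal representations, of total degree $N\geq 2$, over a number field. We prove a spectral reciprocity formula between the first moments of $L(1/2,\Pi\times\wt\pi)$ over $\GL_{\lceil N/2\rceil}$ and over $\GL_{\lfloor N/2\rfloor}$. For odd $N$ the second moment carries an additional Hecke $L$-value. The test vector and the central character are arbitrary, and no temperedness is assumed. All degenerate terms come from iterated residues of the two main integrands, and they are again moments, of lower rank. In particular we obtain a Motohashi formula for the $(2n+1)$-th moment of standard $L$-functions on $\PGL_{n+1}$, and a reciprocity formula for the $2n$-th moment on $\PGL_n$.
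\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motohashi's Formula and Its Relatives}

Motohashi \cite{Mo93} discovered that the fourth moment of the Riemann zeta function is dual to the cubic moment of central $L$-values on $\PGL_2$. Explanations by periods were given in \cite{Re08, MV10, Ne20}. Kwan \cite{Kw24} replaced the cube with $L(1/2,\Pi\times\wt\pi)$ for a Maass cusp form $\Pi$ on $\mathrm{SL}_3(\Z)$. The dual side then averages a $\GL_3\times\GL_1$ $L$-value times a $\GL_1$ $L$-value. Our starting point is the theorem of Wu \cite[Theorem 1.1]{Wu23}, which establishes this identity over number fields for every smooth vector in a cuspidal representation of $\GL_3$. Eisenstein data on $\GL_3$ were treated by Kwan \cite{Kw23} over $\mathbb{Q}$, and in general by Yang \cite{Ya25}.

For $\Pi$ of degree four there are formulas with $\GL_2$ on both sides, due to Kuznetsov and Motohashi \cite{Mo03}, Blomer--Khan \cite{BK19} and Blomer--Li--Miller \cite{BLM19}. In higher rank, Jana--Nunes \cite{JN21} and Miao \cite{Mi21} found a formula over $\GL_n$ for the sum of two cuspidal representations of degrees $n+1$ and $n-1$. At the end of their introduction, Jana and Nunes ask for formulas with non-cuspidal data, with degrees $n+r$ and $n-r$, and with a cuspidal representation of $\GL_{2n}$. A partial reciprocity for the second moment on $\GL_n\times\GL_n$, whose dual side involves $\GL_2$, was recently obtained in \cite{DJN26}.

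We give one formula for every degree $N$ and every isobaric type. It covers each of the moments in the questions of Jana and Nunes. The main difficulty lies in the non-cuspidal case, which includes the power moments. There the function to be expanded spectrally is not square-integrable, and degenerate terms of many ranks appear.

\subsection{Main Results}

\subsubsection{The Two Moments}

Let $\F$ be a number field with adele ring $\A$ and standard additive character $\psi$. Fix
$$N\geq 2,\qquad p=\lceil N/2\rceil,\qquad q=\lfloor N/2\rfloor,\qquad \Pi=\Pi_1\boxplus\cdots\boxplus\Pi_a,$$
where $\Pi_i$ is unitary cuspidal on $\GL_{d_i}(\A)$ and $\sum d_i=N$. For a set of indices $I$ put $\Pi_I=\boxplus_{i\in I}\Pi_i$ and $d_I=\sum_{i\in I}d_i$. Let $S$ be a finite set of places containing the infinite ones and those where $\Pi$ or $\psi$ ramifies, so large that the ring $\mathfrak{o}_S$ of $S$-integers is principal. Our test vectors are all elements $W$ of the smooth Whittaker model $\Whi=\Whi(\Pi_S,\psi)$.

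Write $\rho[z]=\rho\otimes|\det|^z$. A cuspidal representation, unitary or not, is uniquely $\rho=\rho^0[z]$ with the central character of $\rho^0$ trivial on $\R_+$, and we put $\Re\rho=\Re z$. Let $\Sp_m$ be the complex manifold of tuples $\pi=(\rho_1,\dots,\rho_k)$ of cuspidal representations unramified outside $S$, of total degree $m$; so $\Sp_0$ is a point. We also write $\pi$ for the induced representation. Put
\begin{equation}\label{eq:measure}
\int_{(x)}\Phi(\pi)\,\ud\pi=\sum_k\frac{1}{k!}\sum_{\rho_1^0,\dots,\rho_k^0}\int_{\Re z_1=\cdots=\Re z_k=x}\Phi\big(\rho_1^0[z_1],\dots,\rho_k^0[z_k]\big)\prod_j\frac{\ud z_j}{2\pi i}.
\end{equation}
For $x=0$ this is an integral over the generic spectrum of $\GL_m$, both cuspidal and continuous. Integrals with fixed central character are normalized by $\int_{(x)}\Phi\,\ud\pi=\int_{(mx)}\big(\int_{\omega_\pi=\eta}\Phi\big)\ud\eta$. For $m<N$ and $\pi\in\Sp_m$ let
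\begin{equation}\label{eq:Theta}
\Theta(W\mid\pi)=\frac{L^S(1/2,\Pi\times\wt\pi)}{\Lad(\pi)}\,h(W\mid\pi),\qquad
h(W\mid\pi)=\sum_{e}\Psi(\half,W,W_{e^\vee})\,W_e(1),
\end{equation}
$$\Lad(\pi)=\prod_j\Res_{s=1}L^S(s,\rho_j\times\wt\rho_j)\prod_{j\neq j'}L^S(1,\rho_j\times\wt\rho_{j'}).$$
Here $\Psi$ is the Rankin--Selberg integral over $\F_S$ and $e,e^\vee$ run through dual bases of $\pi_S,\wt\pi_S$ (see \S\ref{sec:notation}). For $m=0$ we put $\Theta=W(1)$.

The dual weight is defined with
$$w=\begin{pmatrix}&1_q\\1_p&\end{pmatrix},\qquad n(x)=\begin{pmatrix}1_p&x\\&1_q\end{pmatrix}.$$
Let $\mathcal{X}$ be the space of $p\times q$ matrices over $\F_S$ with zero first column. We integrate over it one diagonal $i-j=d$ at a time, the smallest $d$ first. For $\sigma\in\Sp_q$ and $\chi\in\Sp_1$ put
\begin{equation}\label{eq:dualweight}
\begin{aligned}
\wt h(W\mid\sigma)&=\int_{\mathcal{X}}h(w\,n(x)W\mid\sigma)\,\ud x && (N\text{ even}),\\
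\wt h(W\mid\sigma,\chi)&=\int_{\F_S}\Big(\int_{\mathcal{X}}h(w\,n(x+\beta E_{11})W\mid\sigma)\,\ud x\Big)\chi^{-1}(\beta)|\beta|^{-\frac12}\ud\beta && (N\text{ odd}).
\end{aligned}
\end{equation}
These expressions converge for sufficiently negative real parts and continue meromorphically. The dual integrand is
$$\wt\Theta=\frac{L^S(1/2,\Pi\times\wt\sigma)}{\Lad(\sigma)}\,\wt h(W\mid\sigma),\qquad\text{resp.}\qquad
\wt\Theta=\frac{L^S(1/2,\Pi\times\wt\sigma)\,L^S(1/2,\chi^{-1})}{\Lad(\sigma)\,\zeta^*}\,\wt h(W\mid\sigma,\chi),$$
with $\zeta^*=\Res_{s=1}\zeta_\F^S(s)$. For $\omega\in\Sp_1$ the two moments are
$$\Mom(\omega)=\int_{\pi\in\Sp_p,\ \omega_\pi=\omega}\Theta,\qquad \wt\Mom(\omega)=\int_{\omega_\sigma\chi=\omega}\wt\Theta .$$
All entries, including $\chi$, have a common real part. Throughout, $\chi$ and $\beta$ are to be omitted when $N$ is even.

\subsubsection{The Reciprocity Formula}

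Call $\Pi$ \emph{regular} if for $i\neq j$ we have $\Pi_i\not\simeq\Pi_j$ and $L^S(0,\Pi_i\times\wt\Pi_j)\neq0$. For any $\Pi$, the twist $\Pi_\nu=\boxplus_i\Pi_i[\nu_i]$ is regular when the $\nu_i\in i\R$ are small and distinct.

Let $\Pi$ be regular. In each entry of $\pi$ the integrand $\Theta$ may have simple poles at $\Pi_i[\pm\half]$. For disjoint $I,J$ with $d_I+d_J\leq m$ define a function on $\Sp_{m-d_I-d_J}$ by the iterated residue
\begin{equation}\label{eq:residue}
\Theta_{I,J}(\pi')=(-1)^{|J|}\Res_{\pi=\Pi_I[1/2]\,\boxplus\,\pi'\,\boxplus\,\Pi_J[-1/2]}\Theta(W\mid\pi).
\end{equation}
Take $m=p$ and $d_I+d_J<p$. Let $\Mom_{I,J}(\omega)$ be the integral of $\Theta_{I,J}$ over the $\pi'$ for which the representation $\pi$ in \eqref{eq:residue} has central character $\omega$. The common real part of the entries of $\pi'$ is then
$$x_{I,J}=\frac{\Re\omega-(d_I-d_J)/2}{p-d_I-d_J}.$$
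The degenerate term is the finite sum
$$\Deg(\omega)=\sum\Mom_{I,J}(\omega)\qquad\text{over }(I,J)\neq(\emptyset,\emptyset)\text{ such that }I=\emptyset\text{ or }J=\emptyset\text{ or }|x_{I,J}|<\half .$$
We define $\wt\Theta_{I,J}$ and $\wt\Deg(\omega)$ from $\wt\Theta$ by the same rules. For odd $N$ there is one more index $0$, with $d_0=1$, which stands for the poles $\chi=|\cdot|^{\pm1/2}$.

\begin{theorem}\label{thm:main}
Let $W\in\Whi$ and $\omega\in\Sp_1$.

\noindent(1) Suppose that $\Pi$ is regular, $|\Re\omega|<\half$ and $\Re\omega\notin\frac p2+\Z$. Then
$$\Mom(\omega)+\Deg(\omega)=\wt\Mom(\omega_\Pi\omega^{-1})+\wt\Deg(\omega_\Pi\omega^{-1}),$$
and all the spectral integrals converge absolutely.

\noindent(2) Let $\Pi$ be arbitrary and $\omega$ unitary. Then both moments converge absolutely, and
$$\Mom(\omega)-\wt\Mom(\omega_\Pi\omega^{-1})=\lim_{(\nu,s)\to0}\Big(\wt\Deg_\nu\big(\omega_{\Pi_\nu}\omega^{-1}[-s]\big)-\Deg_\nu\big(\omega[s]\big)\Big).$$
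The limit is taken over real $s\neq0$ and $\nu\in(i\R)^a$ with $\Pi_\nu$ regular. The subscript $\nu$ refers to $\Pi_\nu$ and to the Whittaker function $W_\nu$ of the flat section through $W$.
\end{theorem}

Taking every $\Pi_i$ and $\omega$ to be the trivial character gives the following.

\begin{corollary}\label{cor:power}
For every $n\geq1$ we have, with integrals over the unitary generic spectra,
\begin{align*}
\int_{\substack{\pi\in\Sp_{n+1}\\ \omega_\pi=1}}\frac{L^S(\half,\wt\pi)^{2n+1}}{\Lad(\pi)}h(\pi)&=\frac1{\zeta^*}\int_{\sigma\in\Sp_n}\frac{L^S(\half,\wt\sigma)^{2n+1}L^S(\half,\omega_\sigma)}{\Lad(\sigma)}\wt h(\sigma,\omega_\sigma^{-1})\,\ud\sigma+(\mathrm{DT}),\\
\int_{\substack{\pi\in\Sp_{n}\\ \omega_\pi=1}}\frac{L^S(\half,\wt\pi)^{2n}}{\Lad(\pi)}h(\pi)&=\int_{\substack{\sigma\in\Sp_n\\ \omega_\sigma=1}}\frac{L^S(\half,\wt\sigma)^{2n}}{\Lad(\sigma)}\wt h(\sigma)+(\mathrm{DT}).
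\end{align*}
Here $(\mathrm{DT})$ is the limit in Theorem \ref{thm:main} (2) for $N=2n+1$, resp.\ $N=2n$.
\end{corollary}

\begin{remark}
Let $N=3$, so that $\mathcal{X}=0$ and $\wt h$ is the double zeta integral of \cite{Wu23}. For cuspidal $\Pi$ we have $\Deg=0$, while $\wt\Deg$ has two terms. This is \cite[Theorem 1.1]{Wu23} up to the normalization of measures. For a sum of three characters, $\Deg$ has six terms and $\wt\Deg$ has eight. The case $n=1$ of the first identity in Corollary \ref{cor:power} is Motohashi's duality.
\end{remark}

\begin{remark}
For a pure tensor $W$ both weights are products of local weights. By the theory of Kirillov models, $h$ can be the Bessel transform of any function in $C_c^\infty(\GL_p(\F_S))$. If the Ramanujan conjecture fails, a local weight might have a pole on the unitary spectrum. Proposition \ref{prop:bound} shows that $\Theta$ and $\wt\Theta$ are holomorphic there in any case.
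\end{remark}

\subsubsection{The Regularized Spectral Expansion}

The analytic core of the paper holds for all pairs $m<N$. For regular $\Pi$, let $\Per_m(W)$ be the Whittaker coefficient on $\GL_m$ of the Rankin--Selberg projection of the automorphic form attached to $W$; see \eqref{eq:period}.

\begin{theorem}\label{thm:expansion}
Let $\Pi$ be regular and $1\leq m<N$. Then
$$\Per_m(W)=\sum_{I\cap J=\emptyset,\ d_I+d_J\leq m}\ \int_{(0)}\Theta_{I,J}(\pi')\,\ud\pi',$$
with absolute convergence. Moreover, let $K$ be the complement of $I\cup J$. There is $W_{I,J}\in\Whi(\Pi_{K,S},\psi)$ such that
\begin{equation}\label{eq:shape}
\Theta_{I,J}(\pi')=\frac{L^S(1/2,\Pi_K\times\wt\pi')}{\Lad(\pi')\,L^S(3/2,\Pi_I\times\wt\pi')\,L^S(3/2,\wt\Pi_J\times\pi')}\,h(W_{I,J}\mid\pi').
\end{equation}
\end{theorem}

\begin{remark}
We compare $\Per_p$ with $\Per_q$ by the exchange of roots of Ginzburg--Rallis--Soudry \cite[\S7.1]{GRS11}. For $N=3$ this is the Fourier expansion used by Kwan and Wu. The shape of the odd case was suggested by the duality between the gauge theories $\mathrm{U}(n+1)$ and $\mathrm{U}(n)$ with $2n+1$ flavours \cite{GW09}. For $m=N-1$, the Fourier expansion with degenerate terms appears in Ichino--Yamana \cite{IY15}, and non-tempered terms produced by shifting contours appear in Boisseau's expansion of the Rankin--Selberg period \cite{Bo26}. We use no truncation of periods and compute no ramified residue. Instead we compare two Fourier expansions of $\Per_m$ and separate their terms by Hecke operators.
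\end{remark}

\begin{remark}
As in \cite[Theorem 1.1]{Wu23}, the two weights are explicit functionals of one test vector. We do not compute a kernel for the transform $h\mapsto\wt h$, and we do not estimate the dual moment for particular families.
\end{remark}

\subsection{Notation and Convention}\label{sec:notation}

\subsubsection{Groups and Representations}

We embed $\gp G_m=\GL_m$ in the upper left corner of $\gp G_N$ and put $l=N-m-1$. Let $\gp N_m$ be the upper unipotent subgroup, with its standard character $\psi$, and $w_m$ the longest Weyl element. Put $g^\iota={}^tg^{-1}$ and $g^*=w_mg^\iota w_m$. At $v\in S$ we use the self-dual additive measures and $\ud g=|\det g|^{-m}\prod\ud g_{ij}$. Outside $S$ the groups of integral points have volume one. We write $\|g\|$ for the usual height.

A \emph{smooth representation} over $\F_S$ is the union of its subspaces of fixed level at the finite places, each of which is a smooth Fr\'echet representation of moderate growth at infinity. Continuity always refers to these subspaces. In estimates, $A$ is arbitrarily large, and $B$ is a constant which does not depend on the test vector and may change from line to line.

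We realize $\pi_S$ as induced from the Whittaker models of the $\rho_{j,S}$. We pair it with $\wt\pi_S$ by integrating the Kirillov pairings over the opposite unipotent radical. The functions $W_e$ and $W_{e^\vee}$ are the Jacquet integrals for $\psi$ and $\psi^{-1}$; they are entire in the $z_j$ \cite{CS80, Wa92}. Put
$$\Psi(\half+s,W,W_{e^\vee})=\int_{\gp N_m(\F_S)\backslash\gp G_m(\F_S)}W(g)W_{e^\vee}(g)|\det g|^{s-l/2}\,\ud g .$$
We write $W_\pi^\circ$ for the spherical Whittaker function outside $S$ with $W_\pi^\circ(1)=1$.

Let $\gp Y_m\subset\gp G_N$ be the standard unipotent radical of type $(m+1,1,\dots,1)$, and $\gp U_m=\gp N_m\gp Y_m$. The functional $h(\cdot\mid\pi)$ is $(\gp U_m,\psi)$-equivariant. For a unipotent group $U$ with a character $\psi$ put $F_U(g)=\int_{U(\F)\backslash U(\A)}F(ug)\overline{\psi(u)}\,\ud u$. The Whittaker function of an Eisenstein series for $\Pi$ is $\prod_{i<j}L^S(1,\Pi_i\times\wt\Pi_j)^{-1}$ times the Jacquet integral over $\F_S$ times $W_\Pi^\circ$ \cite{Sh10}. So for regular $\Pi$ there is a unique such form $F_W$ with Whittaker function $W\otimes W_\Pi^\circ$. We put
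\begin{equation}\label{eq:period}
\Per_m(W;g)=|\det g|^{-l/2}(F_W)_{\gp U_m}(g)\quad(g\in\gp G_m(\A)),\qquad \Per_m(W)=\Per_m(W;1).
\end{equation}

\subsubsection{Facts on $L$-functions}

Let $C(\rho^0)$ be the analytic conductor and $\|\pi\|=2+\max_j(C(\rho_j^0)+|z_j|)$. We use the following results for cuspidal $\rho,\rho'$ of degree at most $N$, unramified outside $S$.
\begin{itemize}
\item[(L1)] The completed $L$-function of $\rho\times\wt\rho'$ has finite order and satisfies the functional equation. It is entire unless $\rho'=\rho[z]$, in which case its poles are simple and lie at $s-z\in\{0,1\}$ \cite{MW89, Sh10}.
\item[(L2)] For unitary $\rho,\rho'$ and $H=\|(\rho,\rho')\|$ we have $L^S(s,\rho\times\wt\rho')^{-1}\ll H^B$ for real $s\geq1-H^{-B}$, and $\Res_{s=1}L^S(s,\rho\times\wt\rho)\gg H^{-B}$ \cite{Br06, Br13}. The factors at $S$ are removed by the bounds of \cite{MS04}. The number of $\rho^0$ with $C(\rho^0)\leq H$ is $O(H^B)$ \cite{BTZ22}.
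\item[(L3)] The exponents of a unitary $\rho$ at $v\notin S$ lie in $(-\half,\half)$. An element of $\Sp_m$ is determined up to order by its Satake parameters outside $S$ \cite{JS81}.
\end{itemize}

\section{Technicality with Whittaker Functions}

Let $P=MU$ be a standard parabolic subgroup of $\gp G_m$, with open Bruhat cell $Pw_PU'$. The following lemma adapts the Bruhat filtration argument of \cite{CS80, CHM00}. We include the proof because our inducing representations are not admissible.

\begin{lemma}\label{lem:opencell}
Let $V$ be a smooth representation of $M$ over $\F_S$ or over one $\F_v$, and $f\in\Ind_P^{\gp G_m}V$. There is a Schwartz section $f_0$ on the open cell such that $\Lambda(f)=\Lambda(f_0)$ for every continuous $(\gp N_m,\psi)$-equivariant functional $\Lambda$. In particular, put
$$v_f=\int_{U'}f_0(w_Pu)\overline{\psi(u)}\,\ud u\in V.$$
If $\Lambda$ is the Jacquet integral, convergent or analytically continued, of a Whittaker functional $\ell$ on $V$, then $\Lambda(f)=\ell(v_f)$.
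\end{lemma}

\begin{proof}
If the cell $O=P\backslash Px\gp N_m$ is not open, there is a simple root vector $Z$ with $\ud\psi(Z)\neq0$ and $xZx^{-1}\in\mathrm{Lie}\,U$. At a finite place the twisted Jacquet module of such a cell therefore vanishes, and the claim follows from the exactness of the Jacquet functor. After treating the finite places in turn, we are left with a real group and a Fr\'echet space $V$.

We go through the non-open cells by increasing dimension. Suppose $f$ is flat along the cells preceding $O$. Let $\bar U$ be opposite to $U$. The chart $\Omega=P\backslash P\bar Ux$ meets only cells whose closure contains $O$. Its points are $xtn$, where $t$ and $n$ lie in the lower and upper triangular parts of $x^{-1}\bar Ux$, and $O$ is given by $t=1$. By flatness and moderate growth, the Taylor coefficients of $f$ at $t=1$ are Schwartz functions of $n$. Write $n^{-1}Zn=\sum_ic_i(n)Z_i$ in a basis of $\mathrm{Lie}\,\gp N_m$, and consider
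$$D=\sum_i(Z_i-\ud\psi(Z_i))\circ c_i .$$
This operator preserves the Schwartz sections on $\Omega$ and their filtration by the order of vanishing along $O$. Every $\Lambda$ kills its image.

On a graded piece, $\sum c_iZ_i$ acts through the isotropy action of $Z$ at $x$. This action is trivial on $V$ and nilpotent on the conormal space. The function $\sum Z_i(c_i)$ vanishes on $O$: it is the divergence, for the invariant measure, of the vector field $\sum c_iZ_i$, which is zero there. Thus $D$ acts on each graded piece as $-\ud\psi(Z)$ plus a nilpotent operator, so it is invertible there. Solving order by order and applying Borel's lemma, we find a Schwartz section $f_1$ on $\Omega$ such that $f-Df_1$ is flat along $O$ as well. At the end we obtain a section which is flat outside the open cell, that is, a Schwartz section on it.
\end{proof}

\begin{corollary}\label{cor:uniform}
Let $\pi\in\Sp_m$ vary with the $\Re\rho_j$ in a bounded set. For smooth vectors $e\in\pi_S$ of a fixed level we have
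$$W_e(g)\ll\|g\|^B\,\mathrm{S}_B(e),$$
uniformly in $\pi$, where $\mathrm{S}_B$ is the archimedean Sobolev norm of order $B$.
\end{corollary}

\begin{proof}
We work at one place. Let $V$ be the space of smooth vectors in the Hilbert direct sum of all the inducing representations. By the Sobolev lemma in the Kirillov models, the Whittaker functionals of the summands are bounded uniformly in $\pi$ at each vector of $V$. By Lemma \ref{lem:opencell} the same holds for their Jacquet integrals at each $f\in\Ind V$. The Banach--Steinhaus theorem gives the bound at $g=1$.

At an infinite place we apply this bound to $\pi(g)e$. At a finite place write $g=ntk$. If $W_e(g)\neq0$, the simple roots of $t$ are bounded above. Then $\pi(tk)e$ is fixed by the lower triangular part of a fixed small congruence subgroup. Averaging it over the upper unipotent part does not change its Whittaker functional and gives a vector of fixed level, with norm $\ll\|t\|^B\|e\|$.
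\end{proof}

\begin{lemma}\label{lem:gauge}
Let $0\leq r<m<N$. Let $\phi$ be a smooth function of fixed level on $\gp G_N(\F_S)$ or $\gp G_N(\A)$, all of whose right derivatives are $O(\|g\|^B)$. Suppose $\phi$ transforms on the left by $\psi^{\pm1}$ under the root groups $(i,i+1)$ for $r<i\leq m$. Then for $c\geq c_0(A,B)$ we have
$$\phi(\diag(g_1,t,1)k)\ll\|g_1\|^B\|t\|^{-A}|\det t|^{-c},$$
for $g_1\in\gp G_r$, $t=\diag(t_{r+1},\dots,t_m)$ and $k$ in a compact set.
\end{lemma}

\begin{proof}
Put $\alpha_i=t_i/t_{i+1}$, with $t_{m+1}=1$, and $\langle\alpha\rangle=\prod_v\max(1,|\alpha|_v)$. Differentiating at the infinite places and using the level at the finite ones, we may multiply the trivial bound by any negative power of $\prod\langle\alpha_i\rangle$. Since $\langle\alpha^{-1}\rangle=\langle\alpha\rangle/|\alpha|$, we have $\|t\|^{A+B}\ll\prod(\langle\alpha_i\rangle^2/|\alpha_i|)^{c_0}$ for a suitable $c_0$. As $\det t=\prod\alpha_i^{i-r}$, the product $\|t\|^{A+B}|\det t|^c$ is bounded by a power of $\prod\langle\alpha_i\rangle$ for $c\geq c_0$.
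\end{proof}

\section{Exchange of Roots}

In this section, the statements about $F_W$ and $\Per_m$ assume that $\Pi$ is regular. The local statements hold for all $\Pi$.

\subsection{One Step}

Give real weights to the standard basis vectors. The degree of the elementary matrix $E(u,u')$ is the weight of $u'$ minus the weight of $u$.

\begin{definition}\label{def:datum}
An \emph{exchange datum} consists of the spans $\mathfrak c,\mathfrak x,\mathfrak y$ of three disjoint sets of elementary matrices, and an integral linear form $\lambda$ supported in degree $1$, such that:
\begin{itemize}
\item $\mathfrak x$ and $\mathfrak y$ lie in degree $\half$, and $\mathfrak c$ lies in degrees $\geq1$;
\item $\mathfrak c+\mathfrak x+\mathfrak y$ is closed under multiplication, and $\mathfrak x^2=\mathfrak y^2=0$;
\item the pairing $\lambda(xy-yx)$ on $\mathfrak x\times\mathfrak y$ is perfect over $\Z$.
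\end{itemize}
\end{definition}

Put $C=1+\mathfrak c$, $X=1+\mathfrak x$ and $Y=1+\mathfrak y$. By the grading, $X$ and $Y$ normalize $C$, and $\psi\circ\lambda$ is a character of both $CX$ and $CY$. We denote it by $\psi$. Commutators $[x,y]$ lie in $C$, and $\psi([x,y])$ identifies $X$ with the dual of $Y$. We split the coordinates as $X=X'\times X''$. The factor $X'$ will be trivial in all applications but one.

\begin{lemma}\label{lem:exchange}
(1) Let $V$ be a smooth representation of $\gp G_N(\F_S)$ and $v\in V$. There is a Schwartz function $v':X'(\F_S)\to V$ such that
$$\int_{X''(\F_S)}\ell(x'x''v)\,\ud x''=\ell(v'(x'))$$
for all continuous $(CY,\psi)$-equivariant functionals $\ell$. The integral converges absolutely, and it is a continuous $(CX'',\psi)$-equivariant functional of $v$.

\noindent(2) For $V=\Whi$ we have $(F_v)_{CX''}(1)=\sum_{\xi\in X'(\mathfrak o_S)}(F_{v'(\xi)})_{CY}(1)$.
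\end{lemma}

\begin{proof}
(1) We have $\ell(xyv)=\psi([x,y])\ell(xv)$. By \cite{DM78}, $v$ is a finite sum $\sum_i\int\phi_i(y)yv_i\,\ud y$ with $\phi_i\in C_c^\infty(Y(\F_S))$. Hence $\ell(xv)=\sum_i\widehat\phi_i(x)\ell(xv_i)$, and we take $v'(x')=\sum_i\int\widehat\phi_i(x'x'')x'x''v_i\,\ud x''$. The equivariance is clear, and the continuity follows from the Banach--Steinhaus theorem.

(2) The Fourier coefficients of $y\mapsto F_C(yg)$ on $Y(\F)\backslash Y(\A)$ are the $F_{CY}(\xi g)$ with $\xi\in X(\F)$. Sum them and integrate over $X''(\F)\backslash X''(\A)$. This gives
\begin{equation}\label{eq:exchange}
F_{CX''}(g)=\sum_{\xi\in X'(\F)}\int_{X''(\A)}F_{CY}(\xi x''g)\,\ud x''.
\end{equation}
The form $F_v$ is fixed by the integral points of $Y$ outside $S$. So $(F_v)_{CY}(x)=0$ unless $x\in X(\A)$ is integral outside $S$. Now apply (1).
\end{proof}

\subsection{Comparison of the Two Periods}

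\begin{proposition}\label{prop:period}
For $W\in\Whi$ there is $\wt W\in\Whi$ if $N$ is even, resp.\ $\wt W\in\Sch(\F_S,\Whi)$ if $N$ is odd, with the following properties. For all continuous $(\gp U_q,\psi)$-equivariant functionals $\ell$,
$$\int_{\mathcal X}\ell(w\,n(x+\beta E_{11})W)\,\ud x=\ell(\wt W(\beta)).$$
Moreover $\Per_p(W)=\Per_q(\wt W)$, resp.\ $\Per_p(W)=\sum_{\beta\in\mathfrak o_S}\Per_q(\wt W(\beta))$.
\end{proposition}

\begin{proof}
Name the basis $e_1,\dots,e_p,f_1,\dots,f_q$. Let $\mathfrak n=\mathrm{Lie}(\gp N_p\times\gp N_q)$, and let $\lambda$ be the sum of the entries at $(e_i,e_{i+1})$ and $(f_j,f_{j+1})$. Put
$$\mathfrak x_d=\langle E(e_i,f_j): i-j=d,\ j\geq2\rangle,\qquad \mathfrak y_d=\langle E(f_j,e_i): i-j=d+1,\ i\geq2\rangle,$$
$$\mathfrak c_d=\mathfrak n+\sum_{d'<d}\mathfrak x_{d'}+\sum_{d'>d}\mathfrak y_{d'},\qquad \gp U^{(d)}=1+\mathfrak c_d+\mathfrak x_d=1+\mathfrak c_{d+1}+\mathfrak y_{d+1}.$$
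Then $\gp U^{(p-2)}=\gp U_p$ and $\gp U^{(-q)}=w^{-1}\gp U_qw$, compatibly with the characters. For $1-q\leq d\leq p-2$ take $\mathfrak c=\mathfrak c_d$, $\mathfrak y=\mathfrak y_d$ and $X''=1+\mathfrak x_d$. Take $X'$ trivial, except that $X'=\{1+\beta E(e_1,f_1)\}$ if $N$ is odd and $d=0$.

We check that this is an exchange datum. Give $e_i$ the weight $i$ and $f_j$ the weight $j+d+\half$. The degree conditions hold. A product of two off-diagonal blocks is block diagonal of positive degree, so it lies in $\mathfrak n$. Multiplication by $\mathfrak n$ raises the degree and preserves the conditions $j\geq2$, resp.\ $i\geq2$. Also $\mathfrak nE(e_1,f_1)=0$ and $E(e_1,f_1)\mathfrak n\subset\mathfrak c_0$. Finally, for $x=\sum x_jE(e_{j+d},f_j)$ and $y=\sum y_jE(f_j,e_{j+d+1})$ we have
$$\lambda(xy-yx)=\sum_jy_j(x_j-x_{j+1}),$$
where absent coordinates are zero. If $d\geq p-q$, the coordinates are $x_2,\dots,x_{p-d}$ and $y_1,\dots,y_{p-d-1}$. If $d<p-q$, both $x_j$ and $y_j$ are indexed by $1-d\leq j\leq q$. In both cases the pairing is triangular and unimodular.

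Now apply Lemma \ref{lem:exchange} for $d=p-2,\dots,1-q$ in turn. For odd $N$, the step $d=0$ produces an element of $\Sch(\F_S,\Whi)$, and we take this space as $V$ in the remaining steps. Translating the final vector by $w$ gives $\wt W$.
\end{proof}

In particular $\wt h(W\mid\sigma)=h(\wt W\mid\sigma)$ for even $N$. For odd $N$ we get
\begin{equation}\label{eq:tate}
\wt\Theta(\sigma,\chi)=\Theta(\mathrm Z(\chi)\mid\sigma),\qquad \mathrm Z(\chi)=\frac{L^S(1/2,\chi^{-1})}{\zeta^*}\int_{\F_S}\wt W(\beta)\chi^{-1}(\beta)|\beta|^{-\frac12}\ud\beta .
\end{equation}
Here $\mathrm Z$ is a global Tate integral with values in $\Whi$. It is meromorphic, and rapidly decreasing in vertical strips. Its only possible poles are simple and lie at $\chi=|\cdot|^{\pm1/2}$, and the residue at $|\cdot|^{1/2}$ is $\wt W(0)$. Mellin inversion gives
\begin{equation}\label{eq:mellin}
\sum_{\beta\in\mathfrak o_S}\wt W(\beta)=\Res_{|\cdot|^{1/2}}\mathrm Z+\int_{(-1)}\mathrm Z(\chi)\,\ud\chi=\Res_{|\cdot|^{1/2}}\mathrm Z-\Res_{|\cdot|^{-1/2}}\mathrm Z+\int_{(0)}\mathrm Z(\chi)\,\ud\chi .
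\end{equation}

\subsection{Passage to the Contragredient}

\begin{proposition}\label{prop:dual}
Let $1\leq m<N$ and $W\in\Whi$. There is $W'\in\Whi(\wt\Pi_S,\psi^{-1})$ such that $\Per_m(W;g^*)=\Per_m(W';g)$ for $g\in\gp G_m(\A)$, and
\begin{equation}\label{eq:FE}
L^S(\half+s,\Pi\times\wt\pi)\Psi(\half+s,W,W_{e^\vee})=L^S(\half-s,\wt\Pi\times\pi)\Psi(\half-s,W',W_{e^\vee}^*)
\end{equation}
for all $\pi\in\Sp_m$ and $e^\vee\in\wt\pi_S$. Here $W_{e^\vee}^*(g)=W_{e^\vee}(g^*)$, and $\Per_m(W';g)$ is formed with $\psi^{-1}$.
\end{proposition}

\begin{proof}
Name the basis $e_1,\dots,e_m,f_1,\dots,f_{l+1}$. For $j=2,\dots,l+1$ let $\mathfrak x=\langle E(e_i,f_j)\rangle_i$ and $\mathfrak y=\langle E(f_{j-1},e_i)\rangle_i$. Let $\mathfrak c$ be spanned by the $E(f_u,f_{u'})$ with $u<u'$, the $E(e_i,f_u)$ with $u>j$, and the $E(f_u,e_i)$ with $u<j-1$. Give $f_u$ the weight $u$ and every $e_i$ the weight $j-\half$, and let $\lambda$ be the sum of the entries at $(f_u,f_{u+1})$. These are exchange data, normalized by $\gp G_m$. They lead from $\gp Y_m$ to $\gp Y'=w'\gp Y_m^\iota w'$, where $w'=\diag(w_m,w_{l+1})$.

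Let $W''$ be the vector obtained from $W$ by applying Lemma \ref{lem:exchange} (1) to these data in turn. In \eqref{eq:exchange} take $g\in\gp G_m(\A)$ and move it to the left of $x''$. This produces a factor $|\det g|$ at each step, and the functional $F\mapsto F_{CY}(g)$ is still equivariant. Hence
$$(F_W)_{\gp Y_m}(g)=|\det g|^l(F_{W''})_{\gp Y'}(g).$$
Put $W'(g)=W''(w_Ng^\iota w')$, so that $F_{W'}(g)=F_{W''}(g^\iota w')$. The identity for $\Per_m$ follows.

For $g\in\gp G_m(\F_S)$, the functional $W''\mapsto W'(g)$ is $(\gp Y',\psi)$-equivariant. Therefore
$$W'(g)=\int_{\mathrm M_{l\times m}(\F_S)}W\left(w_N\begin{pmatrix}g&&\\x&1_l&\\&&1\end{pmatrix}^{\iota}w'\right)\ud x .$$
So $\Psi(\half-s,W',W^*_{e^\vee})$ is the dual integral in the local functional equations \cite[Theorem (2.7)]{JPS83}, \cite[Theorem 2.1]{J09}, with both vectors translated by $w_m$. It equals $\Psi(\half+s,W,W_{e^\vee})$ times $\prod_{v\in S}\omega_{\pi_v}(-1)^{N-1}\gamma(\half+s,\Pi_v\times\wt\pi_v,\psi_v)$. The signs multiply to $1$, and the global functional equation gives \eqref{eq:FE}.
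\end{proof}

\section{The Spectral Integrand}

\subsection{Uniform Bounds}

Define a polynomial on each component of $\Sp_m$ by $Q(\pi)=\prod(z^2-\frac14)$. The product runs over the pairs $(i,j)$ such that $\rho_j=\Pi_i[z]$ for some $z$.

\begin{proposition}\label{prop:bound}
Let $\Pi$ be arbitrary. The function $Q(\pi)\Lad(\pi)\Theta(W\mid\pi)$ is holomorphic on $\Sp_m$. When the $\Re\rho_j$ are bounded it is $O(\|\pi\|^{-A})$, and the implied constant is a continuous semi-norm of $W$. For a continuous family of sections $W_\nu$ of $\Pi_\nu$, with $\nu$ in a compact subset of $(i\R)^a$, the function is continuous in $\nu$ and the bound is uniform.
\end{proposition}

\begin{proof}
Only vectors $e$ of the level of $W$ contribute to \eqref{eq:Theta}. So the finite conductor of $\pi$ is bounded, and $\|\pi\|$ is bounded by a polynomial in the size of the infinitesimal character. In the compact picture choose an orthonormal basis of such vectors, independent of the $z_j$ and isotypic under the maximal compact subgroup $\gp K_\infty$. Let $\mu_e$ be the sum of $\|\pi\|$ and the absolute value of the Casimir eigenvalue of $\gp K_\infty$ on $e$. The Sobolev norms of $e$ and $e^\vee$ are polynomially bounded in $\mu_e$. By uniform admissibility, the number of $e$ with $\mu_e\leq H$ is $O(H^B)$.

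By the local theory \cite{JPS83, J09} and (L1), the function
$$Z_e(s)=Q(\pi[-s])\,L^S(\half+s,\Pi\times\wt\pi)\,\Psi(\half+s,W,W_{e^\vee})$$
is entire, of finite order in vertical strips, and continuous in $W$. For large $c$, Corollary \ref{cor:uniform} and Lemma \ref{lem:gauge} show that the integral converges on $\Re s=c$, and that $Z_e(s)\ll\mu_e^B(1+|s|)^B$ there. By \eqref{eq:FE} the same bound holds on $\Re s=-c$. Neither $c$ nor $B$ depends on $W$. The formula
$$Z_e(0)=\frac1{2\pi i}\Big(\int_{\Re s=c}-\int_{\Re s=-c}\Big)Z_e(s)\exp(s^2)\frac{\ud s}s$$
shows that $Z_e(0)$ is holomorphic in the $z_j$ and is $O(\mu_e^B)$.

Now apply to $W$ powers of the Casimir operator of $\gp K_\infty$, and powers of generators of the centre of the enveloping algebra of $\gp G_m$. This multiplies $Z_e(0)$ by the corresponding eigenvalues on $e\in\pi[l/2]$. Hence $Z_e(0)\ll\mu_e^{-A}$. Since $W_e(1)\ll\mu_e^B$, summing over $e$ proves the holomorphy and the bound. The Banach--Steinhaus theorem provides the semi-norm.

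Continuous families of sections form a smooth representation of $\gp G_N(\F_S)$. Applying Lemma \ref{lem:exchange} to it, we can choose $W''_\nu$, and likewise $\wt W_\nu$, as continuous families. Their Whittaker functions have moderate growth uniformly in $\nu$ by Corollary \ref{cor:uniform}. So $Z_e(s)$ is continuous in $\nu$ and uniformly bounded as above on $\Re s=\pm c$, and the last assertion follows.
\end{proof}

Let $\Theta(W\mid\pi;g)$ be obtained from \eqref{eq:Theta} by replacing $W_e(1)$ with $W_e(g_S)W_\pi^\circ(g^S)$. Apply Corollary \ref{cor:uniform} to the unitary representation $\pi[c]$, and use the Casselman--Shalika formula outside $S$. With (L2), the proof above gives on the contour $(-c)$, for $c>\half$,
\begin{equation}\label{eq:gbound}
\Theta(W\mid\pi;g)\ll\|\pi\|^{-A}\|g\|^B|\det g|^{-c},\qquad B\text{ independent of }c .
\end{equation}

\begin{lemma}\label{lem:kuznetsov}
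(1) Let $\varphi(g)=|\det g|^{-l/2}\sum_{\gamma\in\gp N_m(\F)\backslash\gp G_m(\F)}(W\otimes W_\Pi^\circ)(\gamma g)$. For large $c$,
$$\varphi_{\gp N_m}(g)=\int_{(-c)}\Theta(W\mid\pi;g)\,\ud\pi .$$
(2) The function $\Theta(W\mid\pi)$ is symmetric in the entries of $\pi$, and $\Theta(W\mid\pi)=\Theta(W'\mid\wt\pi)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gauge}, $\varphi_c=\varphi|\det|^c$ decays to any prescribed order on $\gp G_m(\F)\backslash\gp G_m(\A)$ once $c$ is large. Let $\pi$ be unitary. With our measures, Rankin--Selberg unfolding shows that the squared Petersson norm of a vector in $\rho_j$, spherical outside $S$, is $\Res_{s=1}L^S(s,\rho_j\times\wt\rho_j)$ times its squared Kirillov norm at $S$. The Eisenstein series $E(e)$ has Whittaker function $\prod_{j<j'}L^S(1,\rho_j\times\wt\rho_{j'})^{-1}W_e\otimes W^\circ_\pi$. Unfolding $\varphi$ therefore gives, for a globally orthonormal basis,
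\begin{equation}\label{eq:globalTheta}
\sum_e\langle\varphi_c,E(e)\rangle\,E(e)_{\gp N_m}(g)=|\det g|^c\,\Theta(W\mid\pi[-c];g).
\end{equation}

(1) Apply Langlands's Parseval formula \cite{MW95} to $\varphi_c$ and the Poincar\'e series of a function in $C_c^\infty(\gp N_m(\A)\backslash\gp G_m(\A),\psi)$. Eisenstein series induced from residual representations are not generic \cite{MW89}, so they drop out. On the remaining spectrum the Plancherel measure is \eqref{eq:measure}. This proves (1) as an identity of distributions in $g$. Both sides are continuous by \eqref{eq:gbound}.

(2) By the functional equations of Eisenstein series, the left side of \eqref{eq:globalTheta} is symmetric. The involution $g\mapsto g^*$ carries the Eisenstein series for $\pi$ isometrically to those for $\wt\pi$, and $\Lad(\pi)=\Lad(\wt\pi)$. So $W_e\mapsto W_e^*$ preserves dual bases. The last identity now follows from \eqref{eq:FE} for unitary $\pi$ with distinct entries. Both statements extend by meromorphic continuation.
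\end{proof}

\subsection{Shifts of Contours}

From now on $\Pi$ is regular, until the proof of Theorem \ref{thm:main} (2). Then $Q$ has simple zeros in each variable. Because of the zeros of $\Lad$, the entries of $\pi$ can only be moved together, up to a small error.

\begin{definition}\label{def:tame}
Let $E\subset\R$ be a compact interval, possibly a point. A symmetric meromorphic function $\Phi$ on $\Sp_m$ is \emph{tame over $E$} if there is $B$ with the following property. On the set
$$\big\{\pi:\ \max\nolimits_j|\Re\rho_j-x|<\|\pi\|^{-B}\text{ for some }x\in E\big\},$$
the function $Q\Phi$ is holomorphic, is $O(\|\pi\|^{-A})$ for all $A$, and vanishes when two entries coincide.
\end{definition}

By Proposition \ref{prop:bound}, Lemma \ref{lem:kuznetsov} and (L2), the function $\Theta$ is tame over every $E$. The vanishing comes from the pole of $L^S(s,\rho\times\wt\rho)$ at $s=1$. If $\Phi$ is tame over $E$, then Cauchy's theorem in the common twist $\pi\mapsto\pi[z]$ shows that $\int_{(x)}\Phi$ is constant on each subinterval of $E$ over which $\Phi$ has no pole.

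Let $x_0=\pm\half$, and let $\Phi$ be tame over $\{x_0\}$. Let $\Res_I\Phi$ be its iterated residue at $\Pi_I[x_0]$. It is a meromorphic function on $\Sp_{m-d_I}$, tame over $\{x_0\}$, and has no pole along $\rho_j=\Pi_i[x_0]$ for $i\in I$. Fix a large $B'$ and put $\delta=R^{-B'}$. Write $\int_{\pm,R}$ for the part of $\int_{(x_0\pm\delta)}$ where $C(\rho_j^0)\leq R$ and $|\Im z_j|\leq R$ for all $j$.

\begin{lemma}\label{lem:shift}
(1) As $R\to\infty$ we have
$$\int_{+,R}\Phi=\sum_I\int_{-,R}\Res_I\Phi+o(1),\qquad \int_{-,R}\Phi=\sum_I(-1)^{|I|}\int_{+,R}\Res_I\Phi+o(1).$$
(2) Let $\pm(x-x_0)>0$. Suppose $\Phi$ is tame over the interval between $x_0$ and $x$, and has no poles over it except over $x_0$. Then $\int_{\pm,R}\Phi\to\int_{(x)}\Phi$.

\noindent(3) If $\Phi$ has no pole over $x_0$, then $\int_{\pm,R}\Phi\to\int_{(x_0)}\Phi$, and the last integral converges absolutely.
\end{lemma}

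\begin{proof}
(1) Consider the rectangles $|\Re z-x_0|\leq\delta$, $|\Im z|\leq R$ in the components with $C(\rho^0)\leq R$. For large $R$, all tuples with entries in these rectangles lie in the set of Definition \ref{def:tame}. On the boundaries, $1/Q$ is bounded by a fixed power of $R$. Apply the residue theorem in each variable. If some variable runs over a horizontal side, then $\|\pi\|\geq R$, and the term is $o(1)$. Terms with two variables at the same pole vanish. There are $k!/(k-|I|)!$ ways to place the poles indexed by $I$ among $k$ entries. This turns the factor $1/k!$ in \eqref{eq:measure} into $1/(k-|I|)!$.

(2) We have $\int_{(x_0\pm\delta)}\Phi=\int_{(x)}\Phi$. On the part omitted in $\int_{\pm,R}$ we have $\|\pi\|\geq R$, so this part is $o(1)$.

(3) By Cauchy's estimates on polydiscs of radius a negative power of $\|\pi\|$, the function $\Phi$ itself is rapidly decreasing on a narrower set of the same shape. Use dominated convergence.
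\end{proof}

\section{Global Distributions}

\subsection{Expansion Far from the Critical Line}

\begin{proposition}\label{prop:far}
For each $I$ with $d_I\leq m$ there is $W_I\in\Whi(\Pi_{I^c,S},\psi)$, with $W_\emptyset=W$, such that for large $c$ and all $g\in\gp G_m(\A^S)$
$$\Per_m(W;g)=\sum_I\int_{(-c)}D_I(\pi')\,W^\circ_{\Pi_I[1/2]\boxplus\pi'}(g)\,\ud\pi',\qquad D_I(\pi'):=\frac{\Theta(W_I\mid\pi')}{L^S(3/2,\Pi_I\times\wt\pi')}.$$
Here $\Theta(W_I\mid\cdot)$ is formed with $\Pi_{I^c}$.
\end{proposition}

\begin{proof}
Let $F=F_W$. Let $F^{(r)}$ be obtained by taking the constant term along the parabolic subgroup of type $(r,N-r)$, and then the Whittaker coefficient on $\gp G_{N-r}$. Expand $F_{\gp Y_m}$ in a Fourier series along column $m+1$. The constant term is $F^{(m)}$, and the other terms are translates of $F_{\gp Y_{m-1}}$ under $\gp G_m(\F)$. Iterating, we get
\begin{equation}\label{eq:fourier}
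F_{\gp Y_m}(g)=\sum_{r=0}^m\ \sum_{\gamma\in P_r(\F)\backslash\gp G_m(\F)}\ \sum_{\gamma'\in\gp N_{m-r}(\F)\backslash\gp G_{m-r}(\F)}F^{(r)}(\diag(1_r,\gamma')\gamma g),
\end{equation}
where $P_r\subset\gp G_m$ has type $(r,m-r)$. By Lemma \ref{lem:gauge}, the sum of the absolute values over $\gamma'$ at $\diag(g_1,g_2)k$ is $\ll\|g_1\|^B|\det g_2|^{-c}$ for all large $c$. For the Levi component of $\gamma g$, the number $|\det g_2|$ is comparable to the height of $\gamma$ in the Grassmannian. Modulo $\gp G_r(\F)$, the height $\|g_1\|$ is bounded by a fixed power of it. So \eqref{eq:fourier} converges absolutely and locally uniformly.

Since $\Pi$ is regular, the constant term of $F$ is $\sum_{d_I=r}F_I$, with $F_I$ in the representation induced from the automorphic realization of $\Pi_I\widehat\otimes\Pi_{I^c}$ \cite[II.1.7]{MW95}. Compare the modulus characters. The exponent of $|\det g_1|$ is $\frac{N-r}2-\frac l2-\frac{m-r}2=\half$, and that of $|\det g_2|$ is $-\frac l2$. Hence the restriction of $|\det|^{-l/2}F_I$ to $\gp G_m(\F_S)$ is a section
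$$f_I\in\Ind_{P_r}^{\gp G_m}V,\qquad V=\Pi_{I,S}[\half]\ \widehat\otimes\ \Pi_{I^c,S}[-\tfrac l2]\big|_{\gp G_{m-r}} .$$
Note that the number $l$ is the same for $(N-r,m-r)$ as for $(N,m)$.

Multiply \eqref{eq:fourier} by $|\det g|^{-l/2}$ and take the Whittaker coefficient on $\gp G_m$. Only the open cell of $P_r\backslash\gp G_m$ survives. So the contribution of $I$ is
\begin{equation}\label{eq:jacquet}
\int_{U'(\A)}\phi_I(w_{P_r}ug)\overline{\psi(u)}\,\ud u,
\end{equation}
where $\phi_I$ is the Whittaker coefficient along $\gp N_r\times\gp N_{m-r}$ of the sum over $\gamma'$. Lemma \ref{lem:kuznetsov} (1) for $\Pi_{I^c}$ gives $\phi_I=\int_{(-c)}\phi_{I,\pi'}\,\ud\pi'$. On $\gp G_m(\F_S)$ we have $\phi_{I,\pi'}=\ell_{\pi'}\circ f_I$, where $\ell_{\pi'}$ is the tensor product of the Whittaker functional of $\Pi_I$ with $\Theta(\cdot\mid\pi')$. Outside $S$, $\phi_{I,\pi'}$ is the spherical section induced from $W^\circ_{\Pi_I[1/2]}\otimes W^\circ_{\pi'}$.

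By \eqref{eq:gbound},
$$\phi_{I,\pi'}(\diag(g_1,g_2)k)\ll\|\pi'\|^{-A}\|g_1\|^B\|g_2\|^B|\det g_2|^{-c}$$
with $B$ independent of $c$, and the same holds for any section of $\Ind V$ in place of $f_I$. For the Levi component of $w_{P_r}u$ we have $|\det g_2|\gg\|u\|$, while $\|g_1\|$ and $\|g_2\|$ are bounded by a fixed power of $\|u\|$. So for large $c$ we may interchange the integral \eqref{eq:jacquet} with the integral over $\pi'$.

Outside $S$, the Casselman--Shalika formula \cite{CS80} evaluates the Jacquet integral as
$$L^S(3/2,\Pi_I\times\wt\pi')^{-1}\,W^\circ_{\Pi_I[1/2]\boxplus\pi'}(g).$$
Over $\F_S$ it equals $\ell_{\pi'}(v_{f_I})$ by Lemma \ref{lem:opencell}, with $v_{f_I}\in V$ independent of $\pi'$. We let $W_I$ be the image of $v_{f_I}$ under the Whittaker functional of the first factor.
\end{proof}

By (L2), $D_I$ is tame over $[-c,\half]$ for every $c>0$. Its poles there lie along $\rho_j=\Pi_i[\pm\half]$ with $i\notin I$.

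\subsection{Identification of the Residues}

\begin{proposition}\label{prop:residue}
We have $\Theta_{I,\emptyset}=D_I$ for all $I$.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the spherical Hecke algebra of $\gp G_m(\A^S)$. For $T\in\mathcal H$ let $\widehat T(\pi)$ be its eigenvalue, and put $\widehat T_I(\pi')=\widehat T(\Pi_I[\half]\boxplus\pi')$. These functions are holomorphic and bounded in vertical strips, so multiplication by them preserves tameness. Apply Proposition \ref{prop:far} to both $W$ and $W'$, use Proposition \ref{prop:dual}, and act by $T$. We obtain
\begin{equation}\label{eq:two}
\sum_I\int_{(-c)}D_I\widehat T_I\,\ud\pi'=\sum_J\int_{(c)}D'_J(\wt\pi')\,\widehat T(\pi'\boxplus\Pi_J[-\half])\,\ud\pi',
\end{equation}
where $D'_J$ is attached to $W'$. By Lemma \ref{lem:kuznetsov} (2), $D'_\emptyset(\wt\pi)=\Theta(W\mid\pi)$.

Fix $v\notin S$, and define $T_0\in\mathcal H$ by $\widehat T_0(\pi)=L(\half,\wt\Pi_v\times\pi_v)^{-1}$. This vanishes whenever an entry of $\pi$ is some $\Pi_j[-\half]$. Let $T\in T_0\mathcal H$. Then only $J=\emptyset$ remains in \eqref{eq:two}, and no integrand has a pole over $-\half$. We move all contours towards $x_0=\half$. By Lemma \ref{lem:shift} (1) and (2),
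\begin{equation}\label{eq:limit}
\lim_{R\to\infty}\sum_I\int_{-,R}E_I\widehat T_I\,\ud\pi'=0,\qquad E_I:=D_I-\Theta_{I,\emptyset}.
\end{equation}
Each $E_I$ is tame over $\{\half\}$. Its poles there lie along $\rho_j=\Pi_i[\half]$ with $i\notin I$.

Suppose that some $E_I$ is non-zero, and choose such a set $I_0$ with $r=d_{I_0}$ minimal. Choose $\pi_0'$ on the contour $(\half)$ at which $E_{I_0}$ is finite and non-zero. After a small imaginary twist, $\pi'_{0,v}$ shares no Satake parameter with $\Pi_v[\pm\half]$. Put $\pi_0=\Pi_{I_0}[\half]\boxplus\pi_0'$. Then $\widehat T_0(\pi_0)\neq0$ by (L3).

The Satake parameters at $v$ which contain those of $\Pi_{I,v}[\half]$, for some $I$ with $d_I>r$, form a Zariski closed set. It does not contain the parameter of $\pi_{0,v}$. Choose $T_1$ in the Hecke algebra at $v$ which vanishes on this set and not at $\pi_0$. In \eqref{eq:limit} take $T=T_0T_1T_2$ with $T_2\in\mathcal H$. The terms with $d_I<r$ vanish by minimality, and those with $d_I>r$ vanish because of $T_1$. For $d_I=r$, the factor $T_1$ removes all poles over $\half$. Lemma \ref{lem:shift} (3) gives
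$$\sum_{d_I=r}\int_{(1/2)}E_I\cdot(\widehat{T_0T_1})_I\cdot(\widehat{T_2})_I\,\ud\pi'=0\qquad\text{for all }T_2\in\mathcal H .$$

Consider the finite complex measure $E_I\cdot(\widehat{T_0T_1})_I\,\ud\pi'$ on the pairs $(I,\pi')$, with $\pi'$ taken up to order. Push it forward to the Satake parameters outside $S$ of the unitary representation $\Pi_I\boxplus\pi'[-\half]$. These lie in a compact set on which $\mathcal H$ separates points and is stable under complex conjugation. So the image measure is zero by the Stone--Weierstrass theorem. By (L3) the map is injective outside the null set where $\pi'$ has an entry $\Pi_i[\half]$. Hence the measure itself is zero. But its density is continuous and non-zero at $(I_0,\pi_0')$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
At a generic point $\Pi_I[\half]\boxplus\pi'\boxplus\Pi_J[-\half]$ the function $1/\Lad$ is holomorphic. Indeed, the factors coming from two fixed entries are values $L^S(s,\Pi_i\times\wt\Pi_j)$ with $i\neq j$ and $s\in\{0,1,2\}$, and these are non-zero for regular $\Pi$. So $Q\Theta$ is holomorphic there, and the order of the residues in \eqref{eq:residue} is irrelevant.

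Proposition \ref{prop:residue} is \eqref{eq:shape} for $J=\emptyset$. Apply it to $W'$, and use Lemma \ref{lem:kuznetsov} (2) for $\Pi$ and for $\wt\Pi_{J^c}$. This gives \eqref{eq:shape} for $I=\emptyset$; the sign $(-1)^{|J|}$ comes from $z_j\mapsto-z_j$. Applying this case to $\Pi_{I^c}$ and $W_I$ gives \eqref{eq:shape} in general. The constant $L^S(2,\Pi_I\times\wt\Pi_J)^{-1}$ is absorbed in $W_{I,J}$.

By \eqref{eq:shape} and (L2), $\Theta_{I,J}$ is tame over $[-\half,\half]$, $\Theta_{I,\emptyset}$ is tame over $[-c,\half]$, and $\Theta_{\emptyset,J}$ is tame over $[-\half,c]$. In these ranges their poles come only from indices outside $I\cup J$. Lemma \ref{lem:shift} now yields
\begin{equation}\label{eq:relations}
\begin{gathered}
\int_{(x)}\Theta_{I,J}=\int_{(0)}\Theta_{I,J}\quad(|x|<\half),\\
\int_{(x)}\Theta_{I,\emptyset}=\sum_J\int_{(0)}\Theta_{I,J}\quad(x<-\half),\qquad
\int_{(x)}\Theta_{\emptyset,J}=\sum_I\int_{(0)}\Theta_{I,J}\quad(x>\half).
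\end{gathered}
\end{equation}
Insert the second relation in Proposition \ref{prop:far} with $g=1$.
\end{proof}

\subsection{Separation of the Central Characters}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Apply Theorem \ref{thm:expansion} with $m=p$ and $m=q$ to the two sides of Proposition \ref{prop:period}. For odd $N$ insert \eqref{eq:mellin} and \eqref{eq:tate}. The integrals over $\sigma$ and $\chi$ converge jointly. Indeed $\Theta_{I,J}$ is a continuous functional of the test vector, so its bounds are given by semi-norms by the Banach--Steinhaus theorem, and $\mathrm Z(\chi)$ decreases rapidly. We get
\begin{equation}\label{eq:averaged}
\sum_{I,J}\int_{(0)}\Theta_{I,J}=\Per_p(W)=\sum_{I,J}\int_{(0)}\wt\Theta_{I,J}.
\end{equation}
The relations \eqref{eq:relations} also hold for $\wt\Theta$. For odd $N$ they follow from those in $\sigma$ and the residue theorem in $\chi$.

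Put $\kappa=\Re\omega$. We rearrange the left side of \eqref{eq:averaged} so that all central characters have real part $\kappa$. For $d_I+d_J<p$ we have
$$x_{I,J}<-\half\iff d_I>\tfrac p2+\kappa,\qquad x_{I,J}>\half\iff d_J>\tfrac p2-\kappa .$$
Equality never occurs, since $\kappa\notin\frac p2+\Z$. The two conditions on the degrees exclude each other, and one of them holds whenever $d_I+d_J=p$. For each $I$ with $d_I>\frac p2+\kappa$ we sum over $J$ by \eqref{eq:relations}. For each $J$ with $d_J>\frac p2-\kappa$ we sum over $I$. In every integral now present we may take the contour $(x_{I,J})$. Thus
$$\Per_p(W)=\int_{(\kappa)}(\Mom+\Deg)(\eta)\,\ud\eta+\sum_{d_I=p}(\Theta_{I,\emptyset}+\Theta_{\emptyset,I}).$$
The last sum consists of finitely many numbers, attached to central characters of real part $\pm\frac p2$. The right side of \eqref{eq:averaged} is rearranged in the same way, with $-\kappa$ in place of $\kappa$. By rapid decay, all the integrals with fixed central character converge absolutely, and they are continuous and integrable in $\eta$.

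Now translate $W$ by $\diag(t1_p,1_q)$ with $t\in\F_S^\times$. This multiplies $h(W\mid\pi)$ by $|t|^{p(q-1)/2}\omega_\pi(t)$. In \eqref{eq:dualweight}, move this matrix to the left and rescale $x$ and $\beta$. Since $w\diag(t1_p,1_q)w^{-1}=t\cdot\diag(t^{-1}1_q,1_p)$, the dual weight is multiplied by
$$|t|^{p(q-1)-\frac{q(p-1)}2+\frac{p-q}2}\,(\omega_\Pi\omega_\sigma^{-1}\chi^{-1})(t)=|t|^{\frac{p(q-1)}2}\,(\omega_\Pi\omega_\sigma^{-1}\chi^{-1})(t).$$
The residues transform in the same way, because the poles are simple. Put
$$\Delta(\eta)=(\Mom+\Deg)(\eta)-(\wt\Mom+\wt\Deg)(\omega_\Pi\eta^{-1}).$$
We find that the bounded function $|t|^{-\kappa}\int_{(\kappa)}\Delta(\eta)\eta(t)\,\ud\eta$ is a finite linear combination of quasi-characters of real parts $\pm\frac p2-\kappa\neq0$. It is therefore zero. As $\mathfrak o_S$ is principal, $\F_S^\times$ maps onto the idele class group modulo the units outside $S$. By the injectivity of the Fourier transform and the continuity of $\Delta$, we conclude that $\Delta(\omega)=0$.

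(2) Let $\Pi$ be arbitrary. For small $(\nu,s)$, the two moments for $\Pi_\nu$, $W_\nu$ and $\omega[s]$ are integrals over contours $(\pm s/p)$. On them $1/Q$ is bounded, and $1/\Lad$ is polynomially bounded by (L2). Proposition \ref{prop:bound}, applied to the continuous families $W_\nu$ and $\wt W_\nu$, shows that both moments converge absolutely and are continuous at $(\nu,s)=0$. Now take the limit in (1).
\end{proof}

\end{document}
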